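\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{fact}[theo]{Fact}
\newtheorem{example}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\matd}{\mathcal M_d(\C)}
\newcommand{\Xf}{X_{\rm free}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}

\title[Bochner formula and the spectrum of Gaussian matrices]{On a matrix-weighted Bochner formula and the spectrum of Gaussian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
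We show that the whole spectrum of a $d\times d$ Gaussian random matrix is close to that of its free model as soon as $v\sqrt{\log d}\ll\sigma$, where $\sigma$ and $v$ are the usual variance and covariance parameters. This condition is optimal, and gives the exact threshold for strong asymptotic freeness. We also show that each point of the free spectrum is approached by an eigenvalue, with an error independent of $d$. The proofs rest on a Bochner formula with matrix weights.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Cordero-Erausquin~\cite{CE} proved a Brascamp--Lieb inequality for matrix weights by means of a Bochner formula for vector-valued functions. Our aim is to apply this formula to a question left open by the work of Bandeira, Boedihardjo and van Handel~\cite{BBvH}: under which condition is the spectrum of a Gaussian matrix described by free probability?

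Let $A_0,\ldots,A_m\in\matd$ be Hermitian. Consider
$$X=A_0+\sum_{j=1}^m x_jA_j \qquad\text{and}\qquad \Xf=A_0\otimes 1+\sum_{j=1}^m A_j\otimes s_j,$$
where $x$ is a standard Gaussian vector and $s_1,\ldots,s_m$ are free standard semicircular elements. Every Hermitian matrix with jointly Gaussian entries has the form $X$. The two relevant parameters are
$$\sigma=\Big\|\sum_{j=1}^m A_j^2\Big\|^{1/2},\qquad v=\sup_{|y|=1}\Big\|\sum_{j=1}^m y_jA_j\Big\|_{\HS}.$$
The first gives the scale of the fluctuations of $X$. The square of the second is the norm of the covariance of its entries; we assume $v>0$. Write $d_H$ for the Hausdorff distance.

\begin{theo}[\cite{BBvH,BCSvH}]\label{old}
There is a universal constant $C$ such that
$$\E\, d_H\big(\spec X,\spec \Xf\big)\le C\sqrt{v\sigma}\,(\log 2d)^{3/4}.$$
\end{theo}

The error is negligible with respect to $\sigma$ when $v(\log d)^{3/2}\ll\sigma$, and this is the hypothesis under which strong asymptotic freeness is obtained in~\cite{BBvH}. Block-diagonal examples only force $v(\log d)^{1/2}\ll\sigma$. The exponent $1/2$ is known to be correct in special cases, such as the norm of a matrix with independent entries~\cite{BvH}, or polynomials in GUE matrices with large matrix coefficients~\cite{CGvH}. We prove that it is correct in general, for the entire spectrum.

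\begin{theo}\label{main}
There is a universal constant $C$ such that the following holds.
\begin{enumerate}
\item[a)] For every $\delta>0$,
$$\P\big[\spec X\not\subset \spec\Xf+(-\delta,\delta)\big]\le C d^3\exp\Big(-\frac{\delta^3}{512\, v^2(\sigma+\delta)}\Big).$$
\item[b)] For every $\lambda\in\spec\Xf$, we have $\E\dist(\lambda,\spec X)\le C\sqrt{v\sigma}$.
\end{enumerate}
Consequently,
\begin{equation}\label{haus}
\E\, d_H\big(\spec X,\spec \Xf\big)\le C\Big(\sqrt{v\sigma}+(v^2\sigma\log 2d)^{1/3}+v\sqrt{\log 2d}\Big).
\end{equation}
\end{theo}

The right-hand side of~\eqref{haus} is $o(\sigma)$ exactly when $v\sqrt{\log 2d}=o(\sigma)$. This has the following consequence.

\begin{theo}\label{strong}
For each $N$, let $H_1^N,\ldots,H_k^N$ be independent Hermitian Gaussian matrices of size $d_N\to\infty$. Assume that for every $i$,
$$\|\E H_i^N\|\to0,\qquad \|\E (H_i^N)^2-I\|\to0,\qquad v(H_i^N)\sqrt{\log d_N}\to0 .$$
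Then $\|p(H^N_1,\ldots,H^N_k)\|\to\|p(s_1,\ldots,s_k)\|$ in probability, for every noncommutative polynomial $p$.
\end{theo}

For instance, independent Gaussian band matrices are strongly asymptotically free once the bandwidth is much larger than $\log d$, while Theorem~\ref{old} requires $(\log d)^3$. Example~\ref{opt} shows that the last hypothesis cannot be weakened to $v(H^N_i)\sqrt{\log d_N}\le\varepsilon$, for any fixed $\varepsilon>0$.

Theorem~\ref{old} is proved by interpolating between $X$ and $\Xf$. We work instead in the space $L^2(\gamma;\C^d)$, where $\gamma$ is the Gaussian measure, and take three steps.
\begin{enumerate}
\item[i)] Write the Bochner formula for a matrix weight that need not be positive. Its curvature term reproduces the algebraic relation satisfied by $\Xf$. Its second-order term, which is discarded in the proof of the Brascamp--Lieb inequality, is bounded in terms of $v$.
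\item[ii)] Take the averaged free resolvent as the weight. Deduce that if $\lambda$ is at distance $\delta$ from $\spec\Xf$, then $\lambda-X$ is bounded below on polynomials of degree less than a multiple of $\delta^2/v^2$.
\item[iii)] Convert this bound into exponential decay with respect to the degree, and hence into a probability estimate.
\end{enumerate}
For $d=1$ and $X=vx$, step ii) is the familiar fact that polynomials of degree $n$ carry little Gaussian mass beyond a multiple of $\sqrt n$, and step iii) returns a Gaussian tail. For $d>1$ there is a new difficulty: $\lambda$ may lie in an inner gap of the spectrum, where the weight is indefinite. We then replace positivity by monotonicity in $\lambda$. Part b) comes from the same criterion, with the roles of $X$ and $\Xf$ exchanged and the random resolvent as the weight.

Several ingredients come from elsewhere. Matrix-weighted Bochner arguments were applied to Gaussian matrices by Akbas and Sra~\cite{AS}, who obtained small-ball estimates and the Matrix Spencer theorem; see also~\cite{BK}. Fact~\ref{flip} is the linear algebra behind the Demailly--Skoda theorem~\cite{DS}, and variants of it appear in~\cite{BBvH,AS,BK}. The factorization in Proposition~\ref{gap} goes back to Lehner~\cite{Le}, and step iii) is an argument of Agmon and Combes--Thomas type~\cite{CT}. Approximate solutions of the Dyson equation and linearization are due to Haagerup and Thorbj{\o}rnsen~\cite{HT}.

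There is also a recent preprint, \emph{Matrix concentration and equivalent operators on Fock spaces}, cited in~\cite{BKNPW}, which we have not been able to consult. Bounds for the norm of $X$ follow quickly from Fact~\ref{bochner} alone and may well appear there. We claim no priority for them, nor for the use of Fock spaces. Our concern is the interior of the spectrum and the reverse inclusion.

Step i) is carried out in \S2, step ii) in \S3 and step iii) in \S4. Part b) is proved in \S5, and \S6 contains the proofs of~\eqref{haus} and Theorem~\ref{strong}.

\section{A Bochner formula for Gaussian matrices}

We write $a\lesssim b$ when $a\le Cb$ for a universal constant $C$. Set
$$\eta(M)=\sum_{j=1}^m A_jMA_j,\qquad M\in\matd .$$
This is a positive map, of norm $\sigma^2$. The Gram matrix $[\tr A_jA_k]$ is real symmetric with norm $v^2$, so $\|\sum y_jA_j\|_\HS\le v|y|$ also for complex $y$. By duality, $\sum_j|\tr (A_jM)|^2\le v^2\|M\|_\HS^2$. Applying this to the matrices $M=ee_a^*$, where $e$ is a unit vector and $(e_a)$ is the canonical basis, gives $\sum_j|A_je|^2\le dv^2$. Thus
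\begin{equation}\label{sv}
\sigma\le v\sqrt d.
\end{equation}

\begin{fact}\label{flip}
For $M\in\matd$ and $u_1,\ldots,u_m,w_1,\ldots,w_m\in\C^d$,
$$\Big|\sum_{j,k}\scal{MA_ju_k}{A_kw_j}\Big|\le v^2\|M\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big(\sum_j|w_j|^2\Big)^{1/2}.$$
\end{fact}

\begin{proof}
Introduce the tensors
$$S_{acb}=\sum_j (A_j)_{ac}\,\overline{(w_j)_b},\qquad T_{abc}=\sum_k\overline{(A_k)_{ab}}\,(u_k)_c .$$
The sum to be estimated is $\sum M_{aa'}S_{a'cb}T_{abc}$, so its modulus is at most $\|M\|\,\|S\|_2\|T\|_2$. For fixed $b$, the matrix $(S_{acb})_{a,c}$ is a linear combination of the $A_j$. Hence $\|S\|_2^2\le v^2\sum_j|w_j|^2$. In the same way, $\|T\|_2^2\le v^2\sum_k|u_k|^2$.
\end{proof}

We realize $X$ and $\Xf$ as operators of the same shape. In both cases we have a Hilbert space $\HH=\bigoplus_{p\ge0}\HH_p$ with finite-dimensional summands, each preserved by $\matd$. We also have an operator $D$ that maps $\HH_p$ to $\HH_{p+1}$, and the operator of interest is
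$$A_0+D+D^*.$$
For $M\in\matd$, we define the degree-preserving operator
$$B_M=D^*MD-\eta(M).$$

\medskip\noindent\emph{The free model.} Let $\HH_p=\C^d\otimes(\C^m)^{\otimes p}$. Let $\ell_j$ be the left creation operators on the full Fock space, so that $s_j=\ell_j+\ell_j^*$, and put $D=\sum A_j\otimes\ell_j$. Then $\Xf=A_0+D+D^*$. Since $\ell_j^*\ell_k=\delta_{jk}$, we have $B_M=0$. In particular $\|D\|=\sigma$, and
\begin{equation}\label{crude}
\spec\Xf\subset\spec A_0+[-2\sigma,2\sigma].
\end{equation}
Let $\tau$ be the vacuum state. For $t\notin\spec\Xf$, the matrix $Z(t)=(\mathrm{id}\otimes\tau)(t-\Xf)^{-1}$ satisfies the Dyson equation
\begin{equation}\label{dyson}
\big(t-A_0-\eta(Z(t))\big)Z(t)=I .
\end{equation}
See~\cite{Le,HT} for non-real $t$; the real case follows by continuity.

\medskip\noindent\emph{The Gaussian model.} Let $\HH=L^2(\gamma;\C^d)$, and let $\HH_p$ be the span of the $\C^d$-valued Hermite polynomials of degree $p$. The adjoint of $\partial_j$ is $\partial_j^*=x_j-\partial_j$. Put $D=\sum A_j\partial_j^*$. On polynomials, $A_0+D+D^*$ is multiplication by $X$.

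\begin{fact}\label{bochner}
In the Gaussian model, the norm of $B_M$ on $\HH_p$ is at most $pv^2\|M\|$. In particular, the norm of $D$ on $\HH_p$ is at most $(\sigma^2+pv^2)^{1/2}$.
\end{fact}

\begin{proof}
Let $u_j,w_j$ be $\C^d$-valued polynomials. The relation $\partial_k\partial_j^*=\partial_j^*\partial_k+\delta_{jk}$ gives
\begin{equation}\label{boch}
\E\Big\langle M\sum_j\partial_j^*u_j,\sum_k\partial_k^*w_k\Big\rangle=\E\sum_j\scal{Mu_j}{w_j}+\E\sum_{j,k}\scal{M\partial_ku_j}{\partial_jw_k}.
\end{equation}
For a gradient field and positive $M$, this is the Bochner formula of~\cite{CE} for the weight $Me^{-|x|^2/2}$. We use it for the fields $u_j=A_j\psi$ and $w_k=A_k\varphi$, with $\psi,\varphi\in\HH_p$. It becomes
$$\E\scal{B_M\psi}{\varphi}=\E\sum_{j,k}\scal{MA_j\partial_k\psi}{A_k\partial_j\varphi}.$$
Now apply Fact~\ref{flip}, the Cauchy--Schwarz inequality, and the identity $\sum_j\E|\partial_j\psi|^2=p\,\E|\psi|^2$. The last assertion is the case $M=I$.
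\end{proof}

\section{Spectral gaps and monotone matrix weights}

The next statement applies to both models. It says that a decreasing family of approximate solutions of~\eqref{dyson} produces a gap, whatever the signature of these solutions.

\begin{prop}\label{gap}
Let $n\ge1$ and $\beta\ge0$ be such that $\|B_M\|\le\beta\|M\|$ on $\HH_p$, for all $p<n$ and all $M$. Let $Z$ be a $C^1$ function on $[\lambda-r,\lambda+r]$, with values in the invertible Hermitian matrices and with $Z'\preceq0$. Put
$$\Err(t)=Z(t)^{-1}+\eta(Z(t))+A_0-t .$$
Assume that
$$\beta\|Z'(t)\|+\|\Err'(t)\|\le\frac12\quad\text{for all $t$},\qquad \beta\|Z(\lambda)\|+\|\Err(\lambda)\|\le\frac r4 .$$
Then every $\psi\in\HH_0\oplus\cdots\oplus\HH_{n-1}$ satisfies
$$\|(\lambda-A_0-D-D^*)\psi\|\ge\frac r4\|\psi\| .$$
\end{prop}

\begin{proof}
We work on the finite-dimensional space $\HH_0\oplus\cdots\oplus\HH_n$. Let $D_n$ be the compression of $D$ to this space, and $\Pi_n$ the projection onto $\HH_n$. Consider the Hermitian operator
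$$T(t)=(1-D_n^*Z(t))\,Z(t)^{-1}\,(1-Z(t)D_n).$$
Since $Z(t)D_n$ raises the degree, it is nilpotent. Therefore \emph{$T(t)$ is invertible for every $t$}.

We have $D_n^*ZD_n=(\eta(Z)+B_Z)(1-\Pi_n)$. Expanding the product gives
\begin{equation}\label{T}
T(t)=t-A_0-D_n-D_n^*+\Err(t)-\eta(Z(t))\,\Pi_n+B_{Z(t)}(1-\Pi_n).
\end{equation}
The map $M\mapsto B_M$ is linear, and $\eta(Z')\preceq0$. Hence
$$T'(t)\succeq 1-\|\Err'(t)\|-\beta\|Z'(t)\|\succeq\frac12 .$$
The ordered eigenvalues of $T(t)$ are thus continuous functions that increase at rate at least $1/2$. They never vanish on $[\lambda-r,\lambda+r]$, so at $t=\lambda$ they all have modulus at least $r/2$. In other words, $\|T(\lambda)\psi\|\ge \frac r2\|\psi\|$ for every $\psi$.

If $\Pi_n\psi=0$, then~\eqref{T} reads
$$T(\lambda)\psi=(\lambda-A_0-D-D^*)\psi+\big(\Err(\lambda)+B_{Z(\lambda)}\big)\psi .$$
The last term has norm at most $\frac r4\|\psi\|$, and the result follows.
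\end{proof}

\begin{rem}\label{freegap}
In the free model we may take $\beta=0$ and $n$ arbitrary. The inequality then holds on a dense subspace, and we conclude that $\lambda\notin\spec\Xf$.
\end{rem}

In the Gaussian model we obtain the following $L^2$ inequality.

\begin{prop}\label{L2}
Let $\lambda\in\R$ with $\delta=\dist(\lambda,\spec\Xf)>0$, and let $n=\lfloor\delta^2/(8v^2)\rfloor$. For every polynomial $\psi:\R^m\to\C^d$ of degree less than $n$,
$$\E|(\lambda-X)\psi|^2\ge\Big(\frac\delta8\Big)^2\,\E|\psi|^2 .$$
\end{prop}

\begin{proof}
Take $r=\delta/2$ and $Z(t)=(\mathrm{id}\otimes\tau)(t-\Xf)^{-1}$. By~\eqref{dyson}, $Z$ is invertible and $\Err=0$. Moreover $\|Z(\lambda)\|\le1/\delta$, and on $[\lambda-r,\lambda+r]$,
$$0\preceq -Z'(t)=(\mathrm{id}\otimes\tau)(t-\Xf)^{-2}\preceq 4/\delta^2 .$$
By Fact~\ref{bochner}, Proposition~\ref{gap} applies with $\beta=\delta^2/8$.
\end{proof}

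\section{Proof of the inclusion of the spectrum}

Put
$$q(\delta)=\frac{\delta^3}{512\,v^2(\sigma+\delta)}.$$
This function is increasing, and $q(2\delta)\ge4q(\delta)$.

\begin{fact}\label{window}
Let $\delta=\dist(\lambda,\spec\Xf)>0$ and $J=[\lambda-\delta/16,\lambda+\delta/16]$. The expected number of eigenvalues of $X$ in $J$ is at most $5d\,e^{-q(\delta)}$.
\end{fact}

\begin{proof}
Let $n$ be as in Proposition~\ref{L2}. If $n=0$, then $q(\delta)\le1/64$ and there is nothing to prove, so assume $n\ge1$. Put $h=\sigma+\delta$, and define $\varepsilon>0$ by $e^\varepsilon-1=\delta/(64h)$. Let $W$ be the operator on $L^2(\gamma;\C^d)$ that acts on $\HH_p$ as multiplication by
$$w_p=\max\big(e^{\varepsilon(n-p)}-1,\,0\big).$$
Its range consists of polynomials of degree less than $n$.

We first estimate the commutator $[X,W]=[D,W]+[D^*,W]$, which has finite rank. On $\HH_p$, the two terms are $(w_p-w_{p+1})D$ and $(w_p-w_{p-1})D^*$. Both vanish when $p>n$. When $p\le n$, the scalar factors have modulus at most $(e^\varepsilon-1)(w_p+1)$, and $D,D^*$ have norm at most $h$ by Fact~\ref{bochner}. Therefore
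$$\|[X,W]\varphi\|\le 2h(e^\varepsilon-1)\|(W+1)\varphi\|=\frac\delta{32}\|(W+1)\varphi\|.$$

Let $P$ be the orthogonal projection given by multiplication by the matrix $\mathbf 1_J(X)$, and let $L=\|WP\|$, which is finite. Take a unit vector $\varphi$ in the range of $P$. Then $(\lambda-X)\varphi$ also lies in this range and has norm at most $\delta/16$. Proposition~\ref{L2} gives
$$\frac\delta8\|W\varphi\|\le\|(\lambda-X)W\varphi\|\le\|W(\lambda-X)\varphi\|+\|[X,W]\varphi\|\le\frac\delta{16}L+\frac\delta{32}(L+1).$$
Taking the supremum over $\varphi$, we find $L\le1$.

Let $\Pi_0$ be the projection onto the constant functions. We have shown that $w_0\|\Pi_0P\|\le1$. Since also $\|\Pi_0P\|\le1$, we get $\|P\Pi_0\|=\|\Pi_0P\|\le2e^{-\varepsilon n}$. Viewing the basis vectors $e_a$ as constant functions,
$$\E\tr\mathbf 1_J(X)=\sum_{a=1}^d\|Pe_a\|^2\le4d\,e^{-2\varepsilon n}.$$
Finally $\varepsilon\ge\delta/(128h)$ and $n\ge\delta^2/(8v^2)-1$, so that $2\varepsilon n\ge q(\delta)-1/64$.
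\end{proof}

We can now prove part a) of Theorem~\ref{main}. We may assume that $q(\delta)\ge1$. Then $\delta\ge v$, and so $\sigma/\delta\le\sqrt d$ by~\eqref{sv}. For $k\ge0$, let
$$F_k=\{t\in\R\;;\ 2^k\delta\le\dist(t,\spec\Xf)<2^{k+1}\delta\}.$$
By~\eqref{crude}, the set $F_k$ is contained in $d$ intervals of length $4\sigma+2^{k+2}\delta$. A maximal $(2^k\delta/16)$-separated subset of $F_k$ therefore has $\lesssim d^{3/2}$ points. The intervals $J$ attached to these points by Fact~\ref{window} cover $F_k$. It follows that the expected number of eigenvalues of $X$ in $\bigcup_kF_k$ is
$$\lesssim d^{5/2}\sum_{k\ge0}e^{-4^kq(\delta)}\lesssim d^{5/2}e^{-q(\delta)},$$
which proves a). \qed

\section{The resolvent as a weight and the reverse inclusion}

We turn to part b). Fix $\lambda\in\R$ and set $\varrho(x)=\dist(\lambda,\spec X(x))$, a $v$-Lipschitz function on $\R^m$. Write $X^\circ=X-A_0$. Let
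$$\delta=K\sqrt{v\sigma},$$
where $K\ge1$ is a universal constant to be chosen. The constants hidden in $\lesssim$ will not depend on $K$.

\begin{prop}\label{rev}
If $K$ is large enough, $\delta\le\sigma$ and $\P[\varrho\ge4\delta]\ge1/2$, then $\lambda\notin\spec\Xf$.
\end{prop}

This implies b). Indeed, let $\lambda\in\spec\Xf$. If $\delta\le\sigma$, then $\varrho$ has a median at most $4\delta$. Its variance is at most $v^2$ by the Gaussian Poincar\'e inequality, and $v\le\delta$, so $\E\varrho\le5\delta$. If $\delta>\sigma$, use~\eqref{crude} to find a unit eigenvector $e$ of $A_0$ whose eigenvalue is within $2\sigma$ of $\lambda$. Then $\E\varrho\le2\sigma+\E|X^\circ e|\le3\delta$.

The rest of this section proves Proposition~\ref{rev}. Note that $v\le\delta\le\sigma$. Define
$$\chi=\min\big(1,(\varrho/\delta-3)_+\big),\qquad d\mu=\frac{\chi^2\,d\gamma}{\int\chi^2\,d\gamma}.$$
Then $|\nabla\chi|\le v/\delta$ and $\int\chi^2\,d\gamma\ge1/2$. For complex $z$ with $|z-\lambda|\le2\delta$, the resolvent $G=(z-X)^{-1}$ is smooth near the support of $\chi$. On this support it satisfies $\|G\|\le1/\delta$ and $\partial_jG=GA_jG$. Put
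$$Z=\E_\mu G,\qquad H=z-A_0-\eta(Z),\qquad Y=X^\circ-\eta(Z),$$
so that $G^{-1}=H-Y$. We want to show that $Z^{-1}$ is close to $H$.

The cutoff contributes the Hermitian matrix
$$\Xi=\frac2\chi\sum_j(\partial_j\chi)A_j,\qquad\text{with}\quad \E_\mu\|\Xi\|^2\le\frac{8v^4}{\delta^2}.$$
Let $F$ be a matrix function that is smooth near the support of $\chi$, with $F$ and $\nabla F$ of polynomial growth there. Gaussian integration by parts gives
\begin{equation}\label{ipp}
\E_\mu[X^\circ F]=\E_\mu\Big[\sum_jA_j\,\partial_jF+\Xi F\Big],\qquad \E_\mu[FX^\circ]=\E_\mu\Big[\sum_j\partial_jF\,A_j+F\,\Xi\Big].
\end{equation}
Finally, let
$$R=\eta(G-Z)+\Xi,\qquad \Theta=\sum_{j,k}A_kGA_jGA_kGA_j .$$
The matrix $\Theta$ is a curvature term. Indeed, the curvature of the weight $G$ in the sense of~\cite{CE} is given by $\partial_j\partial_kG-(\partial_jG)G^{-1}(\partial_kG)=GA_kGA_jG$, and $\Theta$ is obtained by evaluating it on the constant field $(A_j)$. The second identity below is a form of the Bochner formula for this weight and this field.

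\begin{fact}\label{ident}
We have $HZ=I+\E_\mu[RG]$ and $HZH=H+\Delta$, where
$$\Delta=\E_\mu\big[\Theta+\eta(G-Z)\,G\,R+\Xi+\Xi\, GY\big].$$
\end{fact}

\begin{proof}
The first formula of~\eqref{ipp} with $F=G$ gives $\E_\mu[YG]=\E_\mu[RG]$. Since $HG=I+YG$, the first identity follows.

For the second, start from $HGH=H+Y+YGY$. The first formula of~\eqref{ipp}, with $F=I$ and with $F=GY$, gives
$$\E_\mu Y=\E_\mu\Xi-\eta(Z),\qquad \E_\mu[YGY]=\eta(Z)+\E_\mu[RGY].$$
Hence $HZH=H+\E_\mu[\Xi+\Xi GY+\eta(G-Z)GY]$. Now apply the second formula of~\eqref{ipp} to $F=\eta(G-Z)G$, for which
$$\partial_jF=\eta(GA_jG)\,G+\eta(G-Z)\,GA_jG .$$
This yields $\E_\mu[\eta(G-Z)GY]=\E_\mu[\Theta+\eta(G-Z)GR]$.
\end{proof}

\begin{fact}\label{fluct}
For every unit vector $e\in\C^d$, the functions $\eta(G-Z)e$, $\eta(G-Z)^*e$, $Re$ and $R^*e$ have norm $\lesssim v^2\sigma/\delta^2$ in $L^2(\mu)$.
\end{fact}

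\begin{proof}
The function $t\mapsto(z-t)^{-1}$ is $\delta^{-2}$-Lipschitz on $\{t\in\R\,;\ |t-\lambda|\ge3\delta\}$. Extend it by affine interpolation to a $\delta^{-2}$-Lipschitz function $\phi:\R\to\C$. Lipschitz functions of Hermitian matrices are Lipschitz for the Hilbert--Schmidt norm, with the same constant. So $x\mapsto\phi(X(x))$ is $(v/\delta^2)$-Lipschitz with values in $(\matd,\|\cdot\|_\HS)$.

The linear map $M\mapsto\eta(M)e$ has squared Hilbert--Schmidt norm
$$\sum_{a,b}|\eta(e_ae_b^*)e|^2=\sum_{j,k}\tr(A_jA_k)\scal{A_je}{A_ke}\le v^2\sum_j|A_je|^2\le v^2\sigma^2 .$$
By the Gaussian Poincar\'e inequality, $f=\eta(\phi(X))e$ therefore satisfies
$$\E|f-\E f|^2\lesssim v^4\sigma^2/\delta^4 .$$
Now $f=\eta(G)e$ on the support of $\chi$, and $\mu\le2\gamma$. Thus
$$\E_\mu|\eta(G-Z)e|^2=\E_\mu|f-\E_\mu f|^2\le2\,\E|f-\E f|^2 .$$
Replacing $z$ by $\bar z$ treats the adjoint. For $R$ and $R^*$, it remains to observe that $\Xi$ contributes $\lesssim v^2/\delta\le v^2\sigma/\delta^2$.
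\end{proof}

\begin{proof}[Proof of Proposition~\ref{rev}]
We estimate the terms in Fact~\ref{ident} by testing them on unit vectors $e,f$. Fact~\ref{flip}, applied to the families $(GA_je)_j$ and $(G^*A_kf)_k$, gives
$$|\scal{\Theta e}{f}|=\Big|\sum_{j,k}\scal{GA_k(GA_je)}{A_j(G^*A_kf)}\Big|\le\frac{v^2\sigma^2}{\delta^3}.$$
Also $\|Ye\|_{L^2(\mu)}\lesssim\sigma+\sigma^2/\delta\lesssim\sigma^2/\delta$. Using Fact~\ref{fluct} and $v\le\delta\le\sigma$, we obtain
$$\|\Delta\|\lesssim\frac{v^2\sigma^2}{\delta^3}+\frac{v^4\sigma^2}{\delta^5}+\frac{v^2}{\delta}\lesssim\frac{\delta}{K^4},\qquad \|\E_\mu[RG]\|\lesssim\frac{v^2\sigma}{\delta^3}\le\frac1{K^4}.$$

For $K$ large, the first identity of Fact~\ref{ident} shows that $H$ and $Z$ are invertible, with $\|H^{-1}\|\le2\|Z\|\le2/\delta$. The second reads $Z=(I+H^{-1}\Delta)H^{-1}$. Hence
$$\Err(z):=Z^{-1}-H=-\Delta\,(I+H^{-1}\Delta)^{-1},\qquad\|\Err(z)\|\lesssim\delta/K^4 .$$
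The function $\Err$ is holomorphic on the disc $|z-\lambda|<2\delta$. By Cauchy's estimate, $\|\Err'\|\lesssim K^{-4}$ on $[\lambda-\delta,\lambda+\delta]$. On this interval $Z$ is Hermitian and $Z'=-\E_\mu G^2\preceq0$. For $K$ large, Proposition~\ref{gap} thus applies to the free model with $r=\delta$, and Remark~\ref{freegap} gives $\lambda\notin\spec\Xf$.
\end{proof}

\section{Proof of strong asymptotic freeness}

We first finish the proof of Theorem~\ref{main}. Integrating the tail bound in a) gives
$$\E\max_{t\in\spec X}\dist(t,\spec\Xf)\lesssim(v^2\sigma\log2d)^{1/3}+v\sqrt{\log2d}.$$
In the other direction, \eqref{sv} and~\eqref{crude} show that $\spec\Xf$ has a $v$-net with $\lesssim d^{3/2}$ points. For each $\lambda$ in this net, $\dist(\lambda,\spec X)$ is a $v$-Lipschitz function of $x$, and by b) its mean is $\lesssim\sqrt{v\sigma}$. Gaussian concentration gives
$$\E\max_{\lambda\in\spec\Xf}\dist(\lambda,\spec X)\lesssim\sqrt{v\sigma}+v\sqrt{\log2d}.$$
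This proves~\eqref{haus}.

\medskip

For Theorem~\ref{strong} we use two known results. The first is linearization~\cite[Theorem~2.2]{HT}. Let $a_1,\ldots,a_k$ and $y_1,\ldots,y_k$ be self-adjoint elements of two unital $C^*$-algebras. Suppose that
$$\spec\Big(b_0\otimes1+\sum b_i\otimes y_i\Big)\subset\spec\Big(b_0\otimes1+\sum b_i\otimes a_i\Big)$$
for all Hermitian matrices $b_0,\ldots,b_k$ of a common size with entries in $\mathbb Q+i\mathbb Q$. Then $a_i\mapsto y_i$ extends to a unital $*$-homomorphism on $C^*(1,a_1,\ldots,a_k)$. The second is that $C^*(1,s_1,\ldots,s_k)$ is simple when $k\ge2$~\cite{Dy}.

\begin{proof}[Proof of Theorem~\ref{strong}]
Adding an independent GUE matrix if necessary, we may assume $k\ge2$. Fix Hermitian matrices $b_0,\ldots,b_k$ and $\varepsilon>0$, and put
$$X^N=b_0\otimes I+\sum b_i\otimes H_i^N,\qquad S=b_0\otimes1+\sum b_i\otimes s_i .$$

We first compare $\Xf^N$ with $S$. Let $Z_S(t)=(\mathrm{id}\otimes\tau)(t-S)^{-1}$. By~\eqref{dyson} for $S$, the function $Z(t)=Z_S(t)\otimes I$ solves the Dyson equation of $\Xf^N$ with error
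$$\Err(t)=\sum_ib_i\otimes\E H_i^N+\sum_ib_iZ_S(t)b_i\otimes\big(\E(H_i^N-\E H_i^N)^2-I\big).$$
This error and its derivative tend to $0$ uniformly on $\{t\,;\ \dist(t,\spec S)\ge\varepsilon/2\}$. By Remark~\ref{freegap}, with $r=\varepsilon/2$, we get $\spec\Xf^N\subset\spec S+(-\varepsilon,\varepsilon)$ for large $N$.

Next, $\sigma(X^N)$ is bounded and $v(X^N)\le\sum\|b_i\|_\HS\,v(H_i^N)=o((\log d_N)^{-1/2})$. Part a) of Theorem~\ref{main} now gives
$$\P\big[\spec X^N\subset\spec S+(-2\varepsilon,2\varepsilon)\big]\to1 .$$

Take any subsequence. By diagonal extraction, it has a further subsequence along which, almost surely, this inclusion eventually holds for each rational choice of $\varepsilon,b_0,\ldots,b_k$. Fix such an outcome. The sequences $(H_i^N)_N$ are then bounded, and define elements $y_i$ of $\prod_N\mathcal M_{d_N}(\C)\big/\bigoplus_N\mathcal M_{d_N}(\C)$. These satisfy the hypothesis of the linearization theorem with $a_i=s_i$. The resulting homomorphism is injective by simplicity, and hence isometric. So $\limsup\|p(H^N)\|=\|p(s)\|$ for every $p$.

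The same argument applies, for the same outcome, to any further subsequence, so the $\limsup$ is a limit. Since the initial subsequence was arbitrary, we have convergence in probability.
\end{proof}

\begin{example}\label{opt}
Fix $\kappa>0$. Let $H^N$ be block-diagonal, with $\lceil e^{\kappa N}\rceil$ independent GUE blocks of size $N$, normalized so that $\E(H^N)^2=I$. Then $v(H^N)=N^{-1/2}$, so $v(H^N)^2\log d_N\to\kappa$.

By the large deviation principle for the largest eigenvalue~\cite{BDG,AGZ}, a given block has norm greater than $2+\varepsilon$ with probability at least $e^{-N(c_\varepsilon+o(1))}$, where $c_\varepsilon\to0$ as $\varepsilon\to0$. If $c_\varepsilon<\kappa$, then $\|H^N\|>2+\varepsilon$ with probability tending to one, whereas $\|s_1\|=2$. Since $\kappa$ can be arbitrarily small, the thresholds in Theorems~\ref{main} and~\ref{strong} are optimal.
\end{example}

\begin{rem}
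These results determine when the error is $o(\sigma)$, but not its exact order below the threshold. In particular, we do not know whether the right-hand side of~\eqref{haus} can be replaced by $Cv\sqrt{\log 2d}$.
\end{rem}

\end{document}
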